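\documentclass[11pt,oneside]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.15in]{geometry}
\usepackage{hyperref}

\numberwithin{equation}{section}
\newtheorem{thm}[equation]{Theorem}
\newtheorem{prop}[equation]{Proposition}
\newtheorem{lem}[equation]{Lemma}
\newtheorem{cor}[equation]{Corollary}
\newtheorem{goal}[equation]{Goal}
\theoremstyle{definition}
\newtheorem{defn}[equation]{Definition}
\newtheorem{notn}[equation]{Notation}
\newtheorem{rmk}[equation]{Remark}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\fH}{\mathfrak{H}}
\newcommand{\op}{\mathrm{op}}
\DeclareMathOperator{\hgt}{ht}
\DeclareMathOperator{\Mod}{Mod}
\DeclareMathOperator{\Perf}{Perf}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Tor}{Tor}
\DeclareMathOperator{\Wh}{Wh}
\DeclareMathOperator{\fib}{fib}
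\DeclareMathOperator{\cof}{cof}
\DeclareMathOperator*{\colim}{colim}

\title[Homotopy invariance for smooth algebras and group rings]{Homotopy invariance of $K$-theory\\ for smooth algebras and group rings}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
The algebraic $K$-theory of a regular noetherian ring is homotopy invariant, and amalgamated products over such a ring have Mayer--Vietoris sequences. These are theorems of Quillen and Waldhausen. Their proofs need kernels to be finitely generated, and this fails for many noncommutative rings.

We show that a resolution of finite length of the diagonal bimodule is enough. Every smooth and proper dg-algebra over a field, and every algebra of finite Hochschild dimension, is $K$-regular in all degrees. So is the integral group ring of every group of finite cohomological dimension and of every torsion-free linear group. Waldhausen's Nil terms vanish for splittings over these groups. In particular, every poly-free group has trivial Whitehead group.

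The proof is a computation with traces. The effect on $K$-theory of killing a bimodule is cyclically invariant, and we use this invariance to move the problem to the ground ring.
\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

A nilpotent matrix over a field has trace zero, because the kernels of its powers put it in triangular form. Over a ring $A$ the stable obstruction to triangular form lies in the Bass Nil group $NK_1(A)$, where
\[NK_n(A)=\operatorname{coker}\big(K_n(A)\to K_n(A[t])\big).\]
If $A$ is regular coherent, the kernels have finite resolutions by finitely generated projective modules and the obstruction vanishes. Without coherence the kernels need not be finitely generated, however small the global dimension of $A$ is, and the argument stops. In this paper we prove that the Nil groups vanish all the same.

Recall that $A$ is \textbf{$K$-regular} if $K_n(A)\to K_n(A[t_1,\dots,t_m])$ is an isomorphism for all $n\in \Z$ and $m\geq 0$. The $K$-theory of such a ring agrees with Weibel's homotopy $K$-theory $KH$ \cite{We}. We call a ring \textbf{regular noetherian} if it is left noetherian and its finitely generated left modules have finite projective dimension. The first case of our result concerns algebras.

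\begin{thm}[Theorem \ref{thm:algebras}]\label{intro:algebras}
Let $k$ be a commutative regular noetherian ring. The following are $K$-regular:
\begin{enumerate}
\item every smooth and proper dg-$k$-algebra;
\item every flat $k$-algebra $A$ that has finite flat dimension over $A\otimes_k A^\op$.
\end{enumerate}
\end{thm}

The second concerns group rings.

\begin{thm}[Theorem \ref{thm:groups}]\label{intro:groups}
Let $R$ be a regular noetherian ring. Let $G$ be a group of finite cohomological dimension, or a torsion-free linear group, or more generally a torsion-free group in Kropholler's class $\mathbf{LH}\mathfrak F$. Then $RG$ is $K$-regular. In particular, $NK_n(\Z G)=0$ for all $n\in\Z$.
\end{thm}

The third removes the coherence hypothesis from Waldhausen's Mayer--Vietoris theorem \cite{Wa} for group rings.

\begin{thm}[Theorem \ref{thm:graphs}]\label{intro:graphs}
Let $R$ be a regular noetherian ring and let $G$ be the fundamental group of a graph of groups whose edge groups $G_e$ are as in Theorem \ref{intro:groups}. The vertex groups $G_v$ are arbitrary. There is a long exact sequence
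\[\cdots\to \bigoplus_e K_n(RG_e)\to \bigoplus_v K_n(RG_v)\to K_n(RG)\to \bigoplus_e K_{n-1}(RG_e)\to\cdots .\]
\end{thm}

For torsion-free $G$ and regular noetherian $R$, the Farrell--Jones conjecture asserts that the assembly map $BG_+\wedge K(R)\to K(RG)$ is an equivalence. Theorem \ref{intro:graphs} shows that, among groups of finite cohomological dimension, this form of the conjecture passes to amalgamated products, HNN extensions and semidirect products with $\Z$. It follows that it holds for all poly-free groups (Corollary \ref{cor:polyfree}).

\begin{rmk}
These statements are instances of one d\'evissage theorem for ring spectra, Theorem \ref{thm:main}. It uses two features of the bicategory of bimodules from which Campbell and Ponto derive their Riemann--Roch theorems \cite{CP}: traces are cyclically invariant, and the diagonal bimodule of a smooth algebra is built from bimodules that factor through the ground ring. We apply both to $K$-theory in place of Hochschild homology.
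\end{rmk}

Homotopy invariance for regular noetherian rings is due to Bass, Heller and Swan in degree one \cite{BHS} and to Quillen in general \cite{Qu}. Gersten \cite{Ge} and Waldhausen \cite{Wa} treated free algebras and generalized free products over regular coherent rings. The closest predecessor of Theorem \ref{thm:main} is the d\'evissage theorem of Burklund and Levy \cite{BuL}, which also assumes coherence and which is our starting point. Efimov \cite{Ef} proves a theorem of the heart for $KH$ and points out that it is dual to the Dundas--Goodwillie--McCarthy theorem. Levy and Sosnilo \cite{LS} extend the latter theorem beyond connective rings. Our argument belongs to the same circle of ideas. Its main tool, Proposition \ref{prop:rotation}, is a variant of constructions of Land and Tamme \cite{LT1,LT2}.

For group rings, the vanishing of the Nil terms is a prediction of the Farrell--Jones conjecture, and it is known for the many groups for which that conjecture has been proved; see \cite{Lu}. Bartels and L\"uck \cite{BaL} proved the Mayer--Vietoris property for $KH$, where there are no Nil terms, and deduced the $KH$-version of the conjecture for poly-free groups. For $K$-theory the results known to us cover strongly poly-free groups \cite{AFR} and normally poly-free groups \cite{BKW}. We know of no earlier proof of Theorems \ref{intro:algebras}--\ref{intro:graphs} in this generality.

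\begin{rmk}
We do not prove the Farrell--Jones conjecture for all groups of finite cohomological dimension. For these groups Theorem \ref{intro:groups} reduces it to the same statement for $KH$. Also, our hypothesis concerns bimodules. We make no claim about rings that are only known to have finite global dimension.
\end{rmk}

\subsection{Organization}
Section \ref{sec:bimodules} fixes conventions and defines the height of a bimodule. Section \ref{sec:path} breaks the proof into three steps, which are carried out in Sections \ref{sec:killing}, \ref{sec:rotation} and \ref{sec:negligible}. The general theorem is proved in Section \ref{sec:main}. In Section \ref{sec:motivation} we deduce the theorems above.

\section{Bimodules and their heights}\label{sec:bimodules}

Even for an ordinary ring, the proof passes through rings with homotopy groups in negative degrees. So we work with ring spectra from the start.

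\begin{notn}
A \textbf{ring} is an associative ring spectrum in the sense of \cite{HA}. Ordinary rings and dg-algebras are examples. Gradings are homological, and all tensor products, limits and colimits are derived. We write $\Mod_A$ for the stable $\infty$-category of left $A$-modules, $\Perf_A$ for its compact objects, and $U_A$ for $A$ regarded as an $(A,A)$-bimodule.

An \textbf{$A$-ring} is a ring $B$ with a map $A\to B$, or equivalently an algebra in $A$-bimodules. We write $\overline B$ for the $A$-bimodule $\cof(A\to B)$. The free $A$-ring on a bimodule $N$ is $T_A(N)=\bigoplus_{m\geq0}N^{\otimes_A m}$.
\end{notn}

Throughout, $K$ is nonconnective $K$-theory. We use three standard facts; see \cite{BGT} for the first two and \cite{Sa} for the third.
\begin{itemize}
\item[(K1)] $K$ commutes with filtered colimits of rings.
\item[(K2)] Let $\cE$ be a compactly generated stable $\infty$-category, $P$ a compact object, $\langle P\rangle$ the thick subcategory it generates, and $\cE'$ its right orthogonal. There is a fiber sequence $K(\langle P\rangle)\to K(\cE^\omega)\to K(\cE'^\omega)$. The second map is induced by the left adjoint of the inclusion $\cE'\subset \cE$.
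\item[(K3)] $K_{n-1}(A)$ is naturally a retract of $K_n(A[t^{\pm1}])$.
\end{itemize}

A spectrum or module is \textbf{$m$-truncated} if its homotopy groups vanish in degrees above $m$.

\begin{defn}
A right $A$-module $M$ has \textbf{height at most $n$}, written $\hgt M\leq n$, if $M\otimes_AL$ is $n$-truncated for every $0$-truncated left $A$-module $L$. The height of a bimodule is its height as a right module.
\end{defn}

\begin{lem}\label{lem:height}\hfill
\begin{enumerate}
\item $\hgt U_A\leq0$. If $\hgt M\leq n$ then $\hgt M[j]\leq n+j$.
\item The modules of height at most $n$ are closed under extensions, filtered colimits and retracts.
\item If $M$ is a right $A$-module of height at most $n$ and $M'$ is an $(A,A')$-bimodule of height at most $n'$, then $\hgt (M\otimes_AM')\leq n+n'$.
\item Over an ordinary ring, $\hgt M\leq n$ if and only if $M$ has Tor-amplitude in $(-\infty,n]$. In particular, flat modules have height at most $0$.
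\end{enumerate}
\end{lem}

\begin{proof}
The first and third statements are immediate. The second holds because $n$-truncated spectra have these closure properties. For the last, a $0$-truncated module $L$ is the filtered colimit of the modules $\tau_{\geq -j}L$, and each of these is a finite extension of nonpositive shifts of discrete modules.
\end{proof}

\begin{defn}
A ring $A$ \textbf{satisfies d\'evissage} if $K(A)\to K(B)$ is an equivalence for every $A$-ring $B$ with $\hgt\overline B\leq -1$.
\end{defn}

The basic supply of such rings comes from the following theorem.

\begin{thm}[Burklund--Levy {\cite[Thm.~1.1]{BuL}}]\label{thm:BL}
Let $B$ be a $0$-truncated ring. Suppose that $\pi_0B$ is left regular coherent and that $\tau_{\leq-1}B$ has Tor-amplitude in $(-\infty,-1]$ as a right $\pi_0B$-module. Then $K_n(\pi_0B)\to K_n(B)$ is an isomorphism for $n\geq0$.
\end{thm}

\begin{cor}\label{cor:regular}
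Regular noetherian rings satisfy d\'evissage.
\end{cor}

\begin{proof}
Let $R$ be regular noetherian and let $B$ be an $R$-ring with $\hgt\overline B\leq-1$. Then $B$ is $0$-truncated, $\pi_0B=R$ and $\tau_{\leq-1}B=\overline B$. So Theorem \ref{thm:BL} applies to $B$. The hypotheses persist after adjoining any finite number of Laurent variables to $R$ and $B$, so (K3) gives the result in negative degrees.
\end{proof}

Our substitute for coherence says that the identity $1$-cell of $A$ is built from $1$-cells that factor through simpler rings.

\begin{defn}\label{defn:dimension}
Let $\cC$ be a class of rings. A ring $A$ has \textbf{finite dimension over $\cC$} if there is a $d\geq0$ such that $U_A$ lies in the smallest class of $A$-bimodules that
\begin{itemize}
\item is closed under extensions, filtered colimits and retracts, and
\item contains $X\otimes_{A'}Y$ whenever $A'\in\cC$, $X$ is an $(A,A')$-bimodule, $Y$ is an $(A',A)$-bimodule, and $\hgt X\leq a$ and $\hgt Y\leq b$ for some $a,b$ with $a+b\leq d$.
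\end{itemize}
\end{defn}

\section{Path to the main theorem}\label{sec:path}

The statement we are after is the following.

\begin{goal}[Section \ref{sec:main}]\label{goal:main}
A ring of finite dimension over a class of rings that satisfy d\'evissage also satisfies d\'evissage.
\end{goal}

To compare $K(A)$ with $K(B)$, we first build $B$ out of $A$. Given a map of bimodules $z\colon N\to B$, there is a universal ring $B/z$ in which $z$ becomes null. We say that it is obtained by \textbf{killing} $N$.

\begin{goal}[Section \ref{sec:killing}]\label{goal:tower}
If $\hgt\overline B\leq-n$ and $n\geq1$, then $B$ is reached from $A$ by successively killing bimodules of height at most $-n-1$.
\end{goal}

Next we need the effect of one such step on $K$-theory. A shadow on a bicategory \cite{Po} does not distinguish $X\otimes_{A'}Y$ from $Y\otimes_AX$, and the same is true here.

\begin{goal}[Section \ref{sec:rotation}]\label{goal:rotation}
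For $z\colon X\otimes_{A'}Y\to B$, the relative $K$-theory of $B\to B/z$ is a shift of that of an $A'$-ring $A'_z$ with $\overline{A'_z}\simeq Y\otimes_AB\otimes_AX$.
\end{goal}

We use this twice. First, Definition \ref{defn:dimension} breaks any bimodule $N\simeq U_A\otimes_AN$ into pieces that factor through rings $A'$ where d\'evissage is known. This raises heights by as much as $d$, so it proves d\'evissage only when $\overline B$ has very negative height. Second, we take $A'=A$. Then Goals \ref{goal:tower} and \ref{goal:rotation} exchange one $A$-ring of height $-n$ for a sequence of $A$-rings of height $-n-1$. Repeating the exchange recovers what was lost.

\begin{goal}[Section \ref{sec:negligible}]\label{goal:descent}
To prove that $A$ satisfies d\'evissage, it is enough to show that killing bimodules of sufficiently negative height does not change $K$-theory.
\end{goal}

\section{Killing a bimodule}\label{sec:killing}

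\begin{defn}
Let $B$ be an $A$-ring and let $z\colon N\to B$ be a map of $A$-bimodules. Define $B/z$ to be the pushout of rings
\[B/z=B\amalg_{T_A(N)}A,\]
where $T_A(N)\to B$ is induced by $z$ and $T_A(N)\to A$ is induced by the zero map.
\end{defn}

A map of $B$-rings $B/z\to D$ is the same as a nullhomotopy of the composite $N\to B\to D$. In particular there is a canonical map of $A$-bimodules $\cof(z)\to B/z$. If $z=0$, then $B/z$ is $B\amalg_AT_A(N[1])$. The following filtration is a standard form of the James filtration.

\begin{lem}\label{lem:filtration}
The $A$-bimodule $B/z$ is the colimit of a sequence $B=F_0\to F_1\to\cdots$ with
\[F_m/F_{m-1}\simeq (B\otimes_AN[1])^{\otimes_Am}\otimes_AB.\]
The canonical map $\cof(z)\to B/z$ factors through $F_1$. Modulo $B$ it is the map $N[1]\to B\otimes_AN[1]\otimes_AB$ given by the unit of $B$ on both sides.
\end{lem}

\begin{proof}
Form the pushout in filtered $A$-rings, with $A$ and $B$ in filtration $0$ and $N$ in filtration $1$. The underlying object and associated graded functors are monoidal and preserve colimits. Hence they preserve free algebras and pushouts of algebras. The underlying ring is therefore $B/z$. On associated graded objects $z$ is null for weight reasons, so the associated graded ring is $B\amalg_AT_A(N[1])$. Its part of weight $m$ is the one displayed. The tautological nullhomotopy of $z$ lies in filtration $1$, and on associated graded objects it is the inclusion of the generators $N[1]$.
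\end{proof}

\begin{cor}\label{cor:stays}
If $\hgt\overline B\leq-1$ and $\hgt N\leq-2$, then $\hgt\overline{B/z}\leq-1$.
\end{cor}

\begin{proof}
We have $\hgt B\leq0$, so $\hgt (F_m/F_{m-1})\leq-m$ by Lemma \ref{lem:height}.
\end{proof}

\begin{prop}[Goal \ref{goal:tower}]\label{prop:tower}
Let $n\geq1$ and let $B$ be an $A$-ring with $\hgt\overline B\leq-n$. Then $B$ is the colimit of a sequence of $A$-rings $A=B_0\to B_1\to\cdots$ with
\[B_{j+1}=B_j/z_j,\qquad z_j\colon I_j\to B_j,\qquad \hgt I_j\leq-n-1,\qquad \hgt\overline{B_j}\leq-n.\]
\end{prop}

\begin{proof}
Given a map of $A$-rings $B_j\to B$, let $z_j\colon I_j\to B_j$ be its fiber, regarded as a map of $A$-bimodules. The canonical nullhomotopy of $I_j\to B$ extends $B_j\to B$ to $B_{j+1}=B_j/z_j$. By construction the map
\[s\colon B\simeq\cof(z_j)\to B_{j+1}\]
is a bimodule section of $B_{j+1}\to B$. Since $B_j\to B_{j+1}$ factors through $s$ over $B$, the induced map $I_j\to I_{j+1}$ is null. So $\colim_jI_j=0$ and $\colim_jB_j\simeq B$.

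We prove the bounds by induction. They hold for $j=0$, since $I_0=\overline B[-1]$. Suppose they hold for $j$, and put $J=I_j[1]$, so that $\hgt J\leq-n$. The section identifies $I_{j+1}$ with $\cof(s)$. By Lemma \ref{lem:filtration}, $\cof(s)$ has an exhaustive filtration whose quotients are
\[\cof\big(J\to B_j\otimes_AJ\otimes_AB_j\big)\qquad\text{and}\qquad (B_j\otimes_AJ)^{\otimes_Am}\otimes_AB_j\quad(m\geq2).\]
The first is an extension of $\overline{B_j}\otimes_AJ\otimes_AB_j$ by $J\otimes_A\overline{B_j}$. So every quotient has height at most $-2n$, and $-2n\leq-n-1$. Thus $\hgt I_{j+1}\leq-n-1$. Finally, the fiber sequence $I_{j+1}\to\overline{B_{j+1}}\to\overline B$ gives $\hgt\overline{B_{j+1}}\leq-n$.
\end{proof}

\section{Rotation}\label{sec:rotation}

We now prove cyclic invariance. For $B=A$ and $z=0$ this is closely related to the trace property of the $K$-theory of endomorphisms with coefficients \cite{HNS}, and to the comparison between tensor algebras and square-zero extensions in \cite{LT1,LT2}. The idea is to place $B$ and $A'_z$ at the two vertices of one quiver, and then to remove each vertex in turn.

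\begin{prop}[Goal \ref{goal:rotation}]\label{prop:rotation}
Let $B$ be an $A$-ring, $X$ an $(A,A')$-bimodule, $Y$ an $(A',A)$-bimodule, and $z\colon X\otimes_{A'}Y\to B$ a map of $A$-bimodules. There is an $A'$-ring $A'_z$ with $\overline{A'_z}\simeq Y\otimes_AB\otimes_AX$ and an equivalence
\[\fib\big(K(B)\to K(B/z)\big)\simeq\cof\big(K(A')\to K(A'_z)\big).\]
\end{prop}

\begin{proof}
By its universal property, $B/z$ depends only on the induced map of $B$-bimodules $(B\otimes_AX)\otimes_{A'}(Y\otimes_AB)\to B$. So we may assume $A=B$.

\emph{The category.} Let $T=T_{B\times A'}(X\oplus Y)$. A $T$-module $\mathbf L$ consists of a $B$-module $L$, an $A'$-module $L'$, and maps
\[X\otimes_{A'}L'\to L,\qquad Y\otimes_BL\to L'.\]
Composing these maps makes $L$ a module over $S=T_B(X\otimes_{A'}Y)$. The resulting functor $u\colon\Mod_T\to\Mod_S$ has a fully faithful left adjoint $i(L)=(L,Y\otimes_BL)$. The map $z$ defines a ring map $S\to B$, and we write $z^*\colon\Mod_B\to\Mod_S$ for restriction along it. Set
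\[\cE=\Mod_T\times_{\Mod_S}\Mod_B,\]
where the pullback is formed along $u$ and $z^*$. Let $p\colon\cE\to\Mod_B$ be the projection and let $q\colon\cE\to\Mod_{A'}$ send an object to its component $L'$. These functors preserve limits and colimits and are jointly conservative. So they have left adjoints $p_!$ and $q_!$, and $\cE$ is generated by the compact objects $P=p_!B$ and $Q=q_!A'$.

\emph{The two generators.} Since $i$ is fully faithful, $p_!M=(iz^*M,M)$. Hence $pp_!$ is the identity and $\langle P\rangle\simeq\Perf_B$.

The left adjoint of the projection $\cE\to\Mod_T$ sends $\mathbf L$ to
\begin{equation}\label{eq:adjoint}
\Big(\mathbf L\amalg_{iu\mathbf L}iz^*(B\otimes_Su\mathbf L),\ B\otimes_Su\mathbf L\Big).
\end{equation}
Indeed, this is an object of $\cE$ because $u$ inverts $iu\mathbf L\to\mathbf L$. The space of maps from it to an object $(\mathbf L_1,M_1)$ is
\[\operatorname{Map}_T(\mathbf L,\mathbf L_1)\times_{\operatorname{Map}_S(u\mathbf L,z^*M_1)}\operatorname{Map}_B(B\otimes_Su\mathbf L,M_1)\simeq\operatorname{Map}_T(\mathbf L,\mathbf L_1).\]
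The free $T$-module on an $A'$-module $M'$ has components
\[L=S\otimes_BX\otimes_{A'}M',\qquad L'=M'\oplus(Y\otimes_BL).\]
For this module $B\otimes_SL=X\otimes_{A'}M'$. The pushout in \eqref{eq:adjoint} replaces the summand $Y\otimes_BL$ of $L'$ by $Y\otimes_B(B\otimes_SL)$. Therefore
\[qq_!M'\simeq M'\oplus(Y\otimes_BX\otimes_{A'}M'),\]
and the unit of the adjunction is the inclusion of the first summand. The monad $qq_!$ preserves colimits, so it is given by an $A'$-ring $A'_z$. We have $\overline{A'_z}\simeq Y\otimes_BX$ and $\langle Q\rangle\simeq\Perf_{A'_z}$.

\emph{The two quotients.} The right orthogonal of $P$ consists of the objects with $L=0$, and $q$ identifies it with $\Mod_{A'}$. The right orthogonal of $Q$ consists of the objects with $L'=0$. A $T$-module with $L'=0$ is just a $B$-module, on which $S$ acts through the augmentation. So this subcategory is
\[\Mod_B\times_{\Mod_S}\Mod_B\simeq\Mod_{B/z},\]
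where the pullback is formed along the augmentation and $z$. On this subcategory $p$ is restriction along $B\to B/z$. By (K2) we obtain fiber sequences
\[K(B)\to K(\cE^\omega)\to K(A'),\qquad K(A'_z)\to K(\cE^\omega)\to K(B/z).\]
Consider the two composites $K(B)\to K(B/z)$ and $r\colon K(A'_z)\to K(A')$. Their fibers agree, since each is the pullback $K(B)\times_{K(\cE^\omega)}K(A'_z)$.

It remains to identify the composites, which we do by passing to right adjoints. The first is induced by the left adjoint of $p$ restricted to $\Mod_{B/z}$, so it is induced by $B\to B/z$. The composite of $K(A')\to K(A'_z)$ with $r$ is induced by the left adjoint of $q$ restricted to the right orthogonal of $P$, so it is the identity. Hence $\fib(r)\simeq\cof(K(A')\to K(A'_z))$.
\end{proof}

\section{Negligible bimodules}\label{sec:negligible}

In this section the ring $A$ is fixed.

\begin{defn}
An $A$-bimodule $N$ is \textbf{negligible} if $\hgt N\leq-2$ and $K(B)\to K(B/z)$ is an equivalence for every $A$-ring $B$ with $\hgt\overline B\leq-1$ and every map $z\colon N\to B$.
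\end{defn}

\begin{lem}\label{lem:closure}
Negligible bimodules are closed under extensions, filtered colimits and retracts.
\end{lem}

\begin{proof}
The bound on the height is preserved by Lemma \ref{lem:height}. Fix $z\colon N\to B$ with $\hgt\overline B\leq-1$.

Suppose $N'\to N\to N''$ is a cofiber sequence with $N'$ and $N''$ negligible. Let $z'$ be the restriction of $z$ to $N'$. Then $z$ induces a map $z''\colon N''\to B/z'$, and $B/z\simeq(B/z')/z''$ because the two rings have the same universal property. By Corollary \ref{cor:stays} we have $\hgt\overline{B/z'}\leq-1$. So both steps induce equivalences on $K$-theory.

If $N$ is a filtered colimit of negligible bimodules $N_\alpha$, then $B/z$ is the filtered colimit of the rings $B/(z|_{N_\alpha})$, and (K1) applies.

If $\rho\colon\widetilde N\to N$ is a retraction and $\widetilde N$ is negligible, then $B\to B/z$ is a retract of $B\to B/(z\rho)$.
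\end{proof}

\begin{prop}[Goal \ref{goal:descent}]\label{prop:descent}
Suppose there is an $n_0\geq2$ such that every $A$-bimodule of height at most $-n_0$ is negligible. Then $A$ satisfies d\'evissage.
\end{prop}

\begin{proof}
Consider the following statements.
\begin{itemize}
\item[$(\mathrm N_n)$] Every $A$-bimodule of height at most $-n$ is negligible.
\item[$(\mathrm D_n)$] $K(A)\to K(B)$ is an equivalence for every $A$-ring $B$ with $\hgt\overline B\leq-n$.
\end{itemize}
For $n\geq1$, $(\mathrm N_{n+1})$ implies $(\mathrm D_n)$. Indeed, it shows that each map $B_j\to B_{j+1}$ in Proposition \ref{prop:tower} induces an equivalence on $K$-theory, and we conclude by (K1).

For $n\geq2$, $(\mathrm D_n)$ implies $(\mathrm N_n)$. To see this, let $z\colon N\to B$ be a map with $\hgt N\leq-n$ and $\hgt\overline B\leq-1$. Apply Proposition \ref{prop:rotation} with $A'=A$, $X=U_A$ and $Y=N$. The resulting $A$-ring has $\overline{A_z}\simeq N\otimes_AB$, which has height at most $-n$. So $K(A)\simeq K(A_z)$, and therefore $K(B)\simeq K(B/z)$.

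Starting from $(\mathrm N_{n_0})$ and alternating the two implications, we arrive at $(\mathrm D_1)$.
\end{proof}

\section{D\'evissage and homotopy invariance}\label{sec:main}

All the pieces of the general theorem are now in place.

\begin{thm}[Goal \ref{goal:main}]\label{thm:main}
Let $\cC$ be a class of rings that satisfy d\'evissage. Every ring of finite dimension over $\cC$ satisfies d\'evissage.
\end{thm}

\begin{proof}
Let $A$ have finite dimension over $\cC$, and let $d$ be as in Definition \ref{defn:dimension}. Fix an $A$-bimodule $N$ with $\hgt N\leq-d-2$. By Proposition \ref{prop:descent} it is enough to show that $N$ is negligible.

Consider the class of bimodules $M$ for which $M\otimes_AN$ is negligible. By Lemma \ref{lem:closure} it is closed under extensions, filtered colimits and retracts. We claim that it contains each of the generators $M=X\otimes_{A'}Y$ of Definition \ref{defn:dimension}. The bimodule
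\[M\otimes_AN=X\otimes_{A'}(Y\otimes_AN)\]
has height at most $-2$. Let $z\colon M\otimes_AN\to B$ be a map, where $\hgt\overline B\leq-1$. Proposition \ref{prop:rotation} produces an $A'$-ring with
\[\overline{A'_z}\simeq Y\otimes_AN\otimes_AB\otimes_AX.\]
This has height at most $d+(-d-2)+0=-2$. Since $A'$ satisfies d\'evissage, $K(A')\simeq K(A'_z)$, and so $K(B)\simeq K(B/z)$. This proves the claim.

It follows that the class contains $U_A$. Hence $N\simeq U_A\otimes_AN$ is negligible.
\end{proof}

D\'evissage implies homotopy invariance, including its twisted forms.

\begin{cor}\label{cor:tensor}
Suppose $A$ satisfies d\'evissage and $M$ is an $A$-bimodule of height at most $0$. Then $K(A)\to K(T_A(M))$ is an equivalence, and $T_A(M)$ satisfies d\'evissage. In particular, $A$ is $K$-regular.
\end{cor}

\begin{proof}
The ring $T=T_A(M)$ is $A/z$ for the zero map $z\colon M[-1]\to A$. Proposition \ref{prop:rotation}, with $A'=A$, $X=U_A$ and $Y=M[-1]$, gives an $A$-ring with $\overline{A_z}\simeq M[-1]$. This has height at most $-1$, so $K(A)\simeq K(T)$.

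There is a cofiber sequence of $T$-bimodules
\[T\otimes_AM\otimes_AT\to T\otimes_AT\to U_T,\]
and $T$ has height at most $0$ over $A$. So $T$ has finite dimension over $\{A\}$, and Theorem \ref{thm:main} applies. For the last statement, use $A[t]=T_A(U_A)$ and induct on the number of variables.
\end{proof}

\begin{cor}\label{cor:product}
A finite product of rings that satisfy d\'evissage satisfies d\'evissage.
\end{cor}

\begin{proof}
For $A=\prod_hA_h$ we have $U_A=\bigoplus_hA_h\otimes_{A_h}A_h$, and $A_h$ has height at most $0$ over both $A_h$ and $A$.
\end{proof}

\section{The motivating results}\label{sec:motivation}

To obtain the theorems of the introduction, we check Definition \ref{defn:dimension} in each case. The result on graphs of groups needs one more localization sequence.

\subsection{Quillen's theorem for smooth algebras}

A dg-$k$-algebra $A$ is \textbf{smooth} if it is perfect over $A\otimes_kA^\op$ and \textbf{proper} if it is perfect over $k$. Together these conditions say that $A$ is $2$-dualizable \cite{CP}. Of properness we need only an upper bound on the Tor-amplitude.

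\begin{thm}\label{thm:algebras}
Let $k$ be a commutative regular noetherian ring. Let $A$ be either
\begin{enumerate}
\item a smooth dg-$k$-algebra whose Tor-amplitude over $k$ is bounded above, or
\item a flat $k$-algebra of finite flat dimension over $A\otimes_kA^\op$.
\end{enumerate}
Then $A$ satisfies d\'evissage and is $K$-regular.
\end{thm}

\begin{proof}
In both cases $A$ has height at most $a$ over $k$ for some $a$. So $(A\otimes_kA)[j]$ is one of the generators in Definition \ref{defn:dimension} for $\cC=\{k\}$, as soon as $d\geq a+j$. In the first case $U_A$ is a retract of a finite extension of such bimodules. In the second case $U_A$ is a finite extension of shifts of flat $A\otimes_kA^\op$-modules, and each of these is a filtered colimit of finitely generated free modules. So $A$ has finite dimension over $\{k\}$. Apply Corollary \ref{cor:regular}, Theorem \ref{thm:main} and Corollary \ref{cor:tensor}.
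\end{proof}

Every smooth and proper dg-category is Morita equivalent to a smooth and proper dg-algebra, so $K\simeq KH$ for all of them.

\begin{rmk}
Neither hypothesis in the first case can be dropped. Let $k$ be a field. The dual numbers $k[\epsilon]/\epsilon^2$ are proper, and $1+\epsilon t$ is a nonzero element of their $NK_1$. The free dg-algebra on a generator of degree $1$ is smooth but unbounded. By \cite{LT1} its Nil groups are those of the dual numbers, shifted by one degree.
\end{rmk}

Quillen's computation of the $K$-theory of a graded ring \cite{Qu} also extends.

\begin{cor}
Let $A=k\oplus A_1\oplus A_2\oplus\cdots$ be a graded algebra of finite global dimension over a field $k$. Then $K(k)\to K(A)$ is an equivalence. In particular, every finitely generated projective $A$-module is stably free.
\end{cor}

\begin{proof}
The minimal graded free resolution of $U_A$ has terms $A\otimes_k\Tor^A_i(k,k)\otimes_kA$, so it has finite length. By Theorem \ref{thm:algebras}, the evaluations $A[t]\to A$ at $0$ and at $1$ induce the same map on $K$-groups. Precompose them with the homomorphism $A\to A[t]$ that multiplies $A_n$ by $t^n$. This shows that the composite $A\to k\to A$ induces the identity.
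\end{proof}

\subsection{Nil groups of group rings}

Let $\fH$ be the smallest class of groups that contains the finite groups and has the following two properties.
\begin{enumerate}
\item[(a)] If there is a finite-dimensional contractible $G$-CW complex with all stabilizers in $\fH$, then $G\in\fH$.
\item[(b)] If $G$ is a directed union of subgroups in $\fH$, then $G\in\fH$.
\end{enumerate}
A group of finite cohomological dimension acts freely on a finite-dimensional contractible complex, so it is torsion-free and lies in $\fH$. The class $\fH$ contains Kropholler's class $\mathbf{LH}\mathfrak F$, and hence all linear groups and all soluble groups \cite{Kr}.

\begin{thm}\label{thm:groups}
Let $R$ be a regular noetherian ring and let $G\in\fH$. Suppose that the order of every finite subgroup of $G$ is invertible in $R$. Then $RG$ satisfies d\'evissage and is $K$-regular.
\end{thm}

\begin{proof}
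By Corollary \ref{cor:tensor} we only need d\'evissage. The condition on finite subgroups passes to subgroups. So it is enough to prove the theorem for finite groups and to show that it is inherited under (a) and (b).

For a $\Z G$-module $M$ that is free as an abelian group, let $\Phi(M)=RG\otimes_\Z M$. This is an $RG$-bimodule: $G$ acts diagonally on the left, and the remaining actions are on the first factor. We have $\Phi(\Z)=U_{RG}$. For a subgroup $H$ there is an isomorphism of bimodules
\[RG\otimes_{RH}RG\to\Phi(\Z[G/H]),\qquad g\otimes b\mapsto gb\otimes gH.\]
Since $RG$ is free over $RH$, both factors on the left have height at most $0$.

If $G$ is finite, averaging shows that $U_{RG}$ is a retract of $RG\otimes_RRG$. So $RG$ has finite dimension over $\{R\}$.

In case (a), apply $\Phi$ to the cellular chain complex. This exhibits $U_{RG}$ as a finite extension of direct sums of bimodules $(RG\otimes_{RH}RG)[j]$, where $H$ is a stabilizer and $j$ is at most the dimension of the complex. Direct sums are filtered colimits of finite sums. So $RG$ has finite dimension over the group rings of the stabilizers.

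In case (b), write $G=\bigcup_\alpha G_\alpha$. Then $\Z=\colim_\alpha\Z[G/G_\alpha]$, so $U_{RG}$ is the filtered colimit of the bimodules $RG\otimes_{RG_\alpha}RG$. Thus $RG$ has finite dimension over the rings $RG_\alpha$.

In each case Theorem \ref{thm:main} applies, using Corollary \ref{cor:regular} in the first.
\end{proof}

\subsection{Waldhausen's theorem for graphs of groups}

The following argument follows Waldhausen \cite{Wa}, in the form used in \cite{BuL,LT2}. The difference is that d\'evissage is now available for many more edge groups.

\begin{thm}\label{thm:graphs}
Let $R$ be an ordinary ring and let $G$ be the fundamental group of a connected graph of groups. Suppose $RG_e$ satisfies d\'evissage for every edge $e$. Then the canonical map
\[\colim_xK(RG_x)\to K(RG)\]
is an equivalence, where the homotopy colimit is taken over the vertices and edges $x$ of the graph.
\end{thm}

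Together with Theorem \ref{thm:groups}, this gives Theorem \ref{intro:graphs}.

\begin{proof}
By (K1) we may assume that the graph is finite. Each half-edge $h$ has an edge $e(h)$, a vertex $v(h)$, and an injection $\iota_h\colon G_{e(h)}\to G_{v(h)}$.

Let $\cG$ be the category whose objects are the vertices and edges, with $\Hom(x,x)=G_x$. The other morphisms go from edges to vertices. Each half-edge $h$ contributes a copy $G_{v(h)}s_h$ of $G_{v(h)}$ to $\Hom(e(h),v(h))$, with $s_hg=\iota_h(g)s_h$. The classifying space of $\cG$ is the homotopy colimit of the spaces $BG_x$, which is $BG$ \cite{SW}.

Let $\cE$ be the $\infty$-category of presheaves of right $R$-modules on $\cG$. (Perfect left and right modules are dual, so they have the same $K$-theory.) It has compact generators $P_x$ with $\Hom(P_x,P_y)=R[\Hom(x,y)]$. There are no maps from vertices to edges, between distinct vertices, or between distinct edges. So
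\[K(\cE^\omega)\simeq\bigoplus_xK(RG_x).\]
Put $V=\bigoplus_hP_{e(h)}$ and $W=\bigoplus_hP_{v(h)}$. Let $s\colon V\to W$ be the sum of the maps $s_h$, and let $c=\cof(s)$. The right orthogonal of $c$ consists of the presheaves that invert every morphism of $\cG$. These are the $RG$-modules. With $C=\End(c)$, (K2) gives a fiber sequence
\begin{equation}\label{eq:graph}
K(C)\to\bigoplus_xK(RG_x)\to K(RG).
\end{equation}

The ring $A=\prod_hRG_{e(h)}$ acts on the arrow $s$, so $C$ is an $A$-ring. Since $\Hom(W,V)=0$, the bimodule $C$ is the fiber of
\[\End(V)\oplus\End(W)\to\Hom(V,W),\qquad(a,b)\mapsto bs-sa.\]
We examine the component of this map indexed by a pair of half-edges $(h,h')$. Its target $R[\Hom(e(h),v(h'))]$ has one summand $RG_{v(h')}$ for each half-edge that joins $e(h)$ to $v(h')$.
\begin{itemize}
\item The term $\Hom(P_{v(h)},P_{v(h')})$ vanishes unless $v(h)=v(h')$. In that case it maps isomorphically onto the summand indexed by $h$.
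\item The term $\Hom(P_{e(h)},P_{e(h')})$ vanishes unless $e(h)=e(h')$. In that case it maps, up to sign, by $\iota_{h'}$ into the summand indexed by $h'$.
\end{itemize}
So the kernel is $RG_{e(h)}$ if $h=h'$, and it is zero otherwise. The cokernel is the free $R$-module on a subset of $\Hom(e(h),v(h'))$ on which $G_{e(h)}$ acts freely. It follows that $\overline C$ is the $(-1)$-fold shift of a projective right $A$-module. By Corollary \ref{cor:product}, $K(A)\simeq K(C)$.

By additivity, the first map in \eqref{eq:graph} now restricts to $(\iota_h)_*-\mathrm{id}$ on the summand $K(RG_{e(h)})$ of $K(A)$. Its composite with the second map is made null by the isomorphism of $RG$-modules induced by $s_h$. This is the standard presentation of the homotopy colimit and of its canonical map to $K(RG)$.
\end{proof}

Say that a group $G$ \textbf{satisfies assembly} for $R$ if $BG_+\wedge K(R)\to K(RG)$ is an equivalence.

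\begin{cor}\label{cor:assembly}
Let $R$ be regular noetherian and let $G$ be the fundamental group of a graph of groups whose edge groups are torsion-free and lie in $\fH$. If all the vertex and edge groups satisfy assembly for $R$, so does $G$.
\end{cor}

\begin{proof}
The assembly map is natural in the groupoid $BG$, and its source preserves homotopy colimits. Apply Theorems \ref{thm:groups} and \ref{thm:graphs}.
\end{proof}

A group is \textbf{poly-free} if it has a finite series $1=G_0\subset G_1\subset\cdots\subset G_n=G$ in which each $G_{i-1}$ is normal in $G_i$ with free quotient. The $G_i$ are not required to be normal in $G$, and the quotients may have infinite rank.

\begin{cor}\label{cor:polyfree}
Every poly-free group $G$ satisfies assembly for every regular noetherian ring. In particular,
\[\Wh(G)=0,\qquad\widetilde K_0(\Z G)=0,\qquad K_n(\Z G)=0\quad(n<0).\]
\end{cor}

\begin{proof}
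The group $G_i$ acts on the Cayley tree of the free group $G_i/G_{i-1}$, and every vertex and edge has stabilizer $G_{i-1}$. By induction, $G_i$ is torsion-free and lies in $\fH$, and it satisfies assembly by Corollary \ref{cor:assembly}. For $R=\Z$, the groups in the statement are the cokernels of the assembly map in degrees at most one.
\end{proof}

\end{document}
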